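\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calL}{\mathcal L}
\newcommand{\tM}{\widetilde M}
\newcommand{\one}[1]{{\mathbf 1}_{\{#1\}}}
\newcommand{\dd}{\;{\rm d}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ker}{Ker}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[From Kingman to Oseledets in von Neumann algebras]{Ratio ergodic theorems in von Neumann algebras: From Kingman to Oseledets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a pointwise multiplicative ergodic theorem for cocycles with values in a semifinite von Neumann algebra. The normalized products converge almost uniformly, and every vector of an essentially dense subspace has an exact Lyapunov exponent. This proves a conjecture of Bowen, Hayes and Lin. The theorem contains those of Oseledets and Ruelle, and strengthens the limit theorem of Haagerup and Schultz. It holds for unbounded, non-invertible operators, and in ratio form over a conservative $\sigma$-finite base. Over an invertible base we also construct the Oseledets splitting.
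\end{abstract}

\maketitle

\section{Introduction and statement of results}

Oseledets' theorem~\cite{Oseledets} does for products of matrices what Birkhoff's theorem does for sums of numbers. It can be deduced from Kingman's subadditive theorem~\cite{Kingman,Raghunathan}. It extends to compact and quasi-compact operators (see Ruelle~\cite{Ruelle}, and~\cite{Zaidan} for recent work on Banach spaces), and it has metric versions~\cite{KM,KL,GK}. For general bounded operators it fails.

\smallskip

A trace can take the place of compactness, and the Lyapunov spectrum may then be continuous. For an element $a$ of a $\mathrm{II}_1$ factor, Haagerup and Schultz~\cite{HS} used free probability to construct invariant subspaces, and proved that $|a^n|^{1/n}$ converges strongly. For invertible cocycles in a semifinite algebra $(M,\tau)$, Bowen, Hayes and Lin~\cite{BHL} deduced from~\cite{KM} that $\frac1n\log|c_n(x)|$ converges in $L^2(M,\tau)$. With respect to the algebra, these are mean ergodic theorems. They do not give the main conclusion of Oseledets' theorem, which is the growth rate of $\|c_n(x)\xi\|$ for a fixed vector $\xi$. That rate is described in~\cite{BHL} after perturbing $\xi$ with $n$, or through a lower limit, and it is conjectured there that the true limit exists on an essentially dense subspace. For sums, by contrast, pointwise theorems in von Neumann algebras go back to Lance~\cite{Lance} and Yeadon~\cite{Yeadon}; see also~\cite{JX}.

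\smallskip

In this article we prove the pointwise theorem for products. We pull back a quadratic form along the orbit, and truncate it at $1$ after each step. Truncating from below produces the slow vectors, and truncating from above produces the fast linear forms. In both cases one determinant inequality gives the right dimension. The proof uses neither~\cite{HS} nor~\cite{BHL}. Its ergodic input is the ratio version of Kingman's theorem due to Rugh and Thomine~\cite{RT}, so infinite invariant measures are covered as well.

\smallskip

Throughout, $T$ is a conservative, ergodic, measure preserving transformation of a $\sigma$-finite space $(X,\mu)$. We fix $g>0$ with $\int g\dd\mu=1$, and put $g_n:=\sum_{k<n}g\circ T^k$, so that $g_n\to+\infty$ almost everywhere. On a probability space one may take $g_n=n$.

Let $M$ be a von Neumann algebra on a separable Hilbert space $H$, with a normal semifinite faithful trace $\tau$. All projections belong to $M$. We write $\tM$ for the $*$-algebra of $\tau$-measurable operators~\cite{FK}, and $\Ker a$ for the projection onto the kernel of $a$. The singular values of $a\in\tM$ are
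\[
 s_t(a):=\inf\{r\ge0:\ \tau(\one{|a|>r})\le t\}=\inf\{\|ap\|:\ \tau(1-p)\le t\},\qquad t>0,
\]
where $p$ runs over projections. Put $L_m^+(a):=\int_0^m\log^+s_t(a)\dd t$, and let $\calL$ be the $*$-algebra of those $a\in\tM$ with $L_1^+(a)<\infty$.

\begin{definition}
An \emph{integrable cocycle} is a measurable map $c:X\to\calL$ such that $\int L_1^+(c)\dd\mu<\infty$. Its products are $c_0:=1$ and $c_n(x):=c(T^{n-1}x)\cdots c(Tx)c(x)$.
\end{definition}

Measurable means that $c(1+c^*c)^{-1/2}$ is weakly measurable. By the theory of direct integrals, algebraic operations, functional calculus and the trace preserve measurability. The condition $\int\log^+\|c\|\dd\mu<\infty$ is sufficient for integrability.

\begin{theorem}[A pointwise multiplicative ergodic theorem]
\label{thm:main}
Let $c$ be an integrable cocycle. There is a non-increasing, right-continuous function $d:\R\to[0,+\infty]$, tending to $0$ at $+\infty$, with the following properties. Put $\kappa:=\inf\{\lambda: d(\lambda)<\infty\}$, and call $\lambda$ \emph{regular} if $\lambda>\kappa$ and $d$ is continuous at $\lambda$.

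For almost every $x$ there is $\Lambda(x)\in\tM$ with $\Lambda(x)\ge e^\kappa$, and for each $\delta>0$ there is a projection $P$ with $\tau(1-P)<\delta$, such that:
\begin{enumerate}[\rm(i)]
\item $\displaystyle\lim_{n\to\infty}\big\|\big(\max(|c_n(x)|^{1/g_n(x)},e^\kappa)-\Lambda(x)\big)P\big\|=0$;
\item each $c_n(x)P$ is bounded, and for every non-zero $\xi\in PH$,
\[
 \lim_{n\to\infty}\max\big(\|c_n(x)\xi\|^{1/g_n(x)},e^\kappa\big)=\lim_{n\to\infty}\|\Lambda(x)^n\xi\|^{1/n};
\]
\item for regular $\lambda$, the projections $V_\lambda(x):=\one{\Lambda(x)\le e^\lambda}$ are measurable in $x$, and
\[
 \tau(1-V_\lambda(x))=d(\lambda),\qquad V_\lambda(x)=\Ker\big((1-V_\lambda(Tx))c(x)\big).
\]
\end{enumerate}
If $\lim_{t\to\infty}s_t(c)=0$ almost everywhere, and in particular if $\tau$ is finite, then $e^\kappa=0$.
\end{theorem}

We call $d$ the \emph{dimension function} of $c$. Property (i) is \emph{almost uniform} convergence, the usual noncommutative form of convergence almost everywhere. For $M=\mathbb C$ the theorem is Hopf's ratio ergodic theorem. For $M=B(H)$, taking $\delta<1$ forces $P=1$, and we recover the theorems of Oseledets and Ruelle. To our knowledge, (i) and (ii) are new even for the powers of one element of a $\mathrm{II}_1$ factor.

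\smallskip

A linear subspace of $H$ is \emph{essentially dense} if it contains ranges of projections $P$ with $\tau(1-P)$ arbitrarily small. Under the hypotheses of~\cite{BHL} the truncation at $e^\kappa$ is not needed, even when $\tau$ is infinite.

\begin{theorem}[The Bowen--Hayes--Lin conjecture]
\label{thm:BHL}
Let $\mu$ be a probability measure. Let $c$ be a measurable map into the invertible elements of $\tM$, with $\int\|\log|c|\|_{L^2(M,\tau)}\dd\mu<\infty$. For almost every $x$, the sequence $|c_n(x)|^{1/n}$ converges almost uniformly to an operator $\Lambda(x)$, and there is an essentially dense subspace $H_x$ such that
\[
 \lim_{n\to\infty}\frac1n\log\|c_n(x)\xi\|=\lim_{n\to\infty}\frac1n\log\|\Lambda(x)^n\xi\|\qquad\text{for all }\xi\in H_x.
\]
\end{theorem}

When the base is invertible, the filtration splits. As in the matrix theorem of Froyland, Lloyd and Quas~\cite{FLQ}, the operators need not be invertible.

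\begin{theorem}[Oseledets splitting]
\label{thm:split}
In Theorem~\ref{thm:main}, assume that $T$ is invertible. There are measurable fields of projections $U_\lambda$, indexed by the regular $\lambda$ and non-increasing in $\lambda$, such that for each $\lambda$ and almost every $x$, $U_\lambda(Tx)$ is the range projection of $c(x)U_\lambda(x)$, and
\[
 U_\lambda(x)\wedge V_\lambda(x)=0,\qquad U_\lambda(x)\vee V_\lambda(x)=1.
\]
For regular $\lambda<\lambda'$, the Oseledets space $U_\lambda\wedge V_{\lambda'}$ has trace $d(\lambda)-d(\lambda')$.
\end{theorem}

Section~\ref{sec:lemmas} constructs the dimension function and proves the main lemma (Lemma~\ref{lem:main}). Theorems~\ref{thm:main} and~\ref{thm:BHL} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:split} in Section~\ref{sec:split}. These two sections also contain consequences for a single operator (Corollaries~\ref{cor:HS} and~\ref{cor:normal}).

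\section{Main lemmas}
\label{sec:lemmas}

We use the following standard facts, for which see~\cite{FK}. One has $s_t(a)>r$ if and only if $t<\tau(\one{|a|>r})$. Moreover $s_t(a^*)=s_t(a)$, $s_t(a^*a)=s_t(a)^2$, $s_t(ab)\le\|a\|s_t(b)$, $s_{t+u}(a+b)\le s_t(a)+s_u(b)$, and $s_t$ is monotone on positive operators. The rank $\rk a:=\tau(1-\Ker a)=\rk a^*$ is subadditive, and $\rk(ab)\le\min(\rk a,\rk b)$. For projections,
\[
 \tau\Big(p-p\wedge\bigwedge\nolimits_jp_j\Big)\le\sum\nolimits_j\tau(1-p_j).
\]
The inequality $a^*a\le b^*b$ holds if and only if $a=yb$ for a contraction $y\in M$.

For $a\in\calL$ and $t\ge0$, put $L_t(a):=\int_0^t\log s_u(a)\dd u\in[-\infty,+\infty)$. Then $L_m^+(a)=\max_{0\le t\le m}L_t(a)$, and the maximum is attained at $t=\min(m,\tau(\one{|a|>1}))$. The Weyl--Horn inequality~\cite[Theorem 4.2]{FK} states that
\begin{equation}
\label{eq:horn}
 L_t(ab)\le L_t(a)+L_t(b),\qquad\text{whence}\qquad L_m^+(ab)\le L_m^+(a)+L_m^+(b).
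\end{equation}
It passes from $M$ to $\calL$ by truncation. Indeed, cut $a$ on the left and $b$ on the right by spectral projections whose complements have total trace at most $\eta$. This gives $\int_\eta^t\log s_u(ab)\dd u\le L_{t-\eta}(a)+L_{t-\eta}(b)$, and we let $\eta\to0$.

\smallskip

We need the following case of~\cite[Theorem 1.3]{RT}. If $f_n\ge0$ are integrable and $f_{n+k}\le f_n+f_k\circ T^n$, then almost everywhere
\begin{equation}
\label{eq:kingman}
 \lim_n\frac{f_n}{g_n}=\lim_n\frac1n\int f_n\dd\mu=\inf_n\frac1n\int f_n\dd\mu.
\end{equation}
Given an integrable cocycle $c$, $\lambda\in\R$ and integers $m,n\ge1$, set
\[
 F_m^n(\lambda):=\frac1n\int L_m^+(e^{-\lambda g_n}c_n)\dd\mu,\qquad F_m:=\inf_nF_m^n,\qquad
 d_n(\lambda):=\tau\big(\one{|c_n|>e^{\lambda g_n}}\big).
\]

\begin{lemma}
\label{lem:dim}
There is a non-increasing, right-continuous function $d:\R\to[0,+\infty]$ such that, for almost every $x$, $d_n(\lambda)\to d(\lambda)$ for all $\lambda$ outside a fixed countable set. Moreover,
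\begin{equation}
\label{eq:F}
 \lim_nF_m^n(\lambda)=F_m(\lambda)=\int_\lambda^\infty\min(m,d(\theta))\dd\theta.
\end{equation}
In particular $d$ tends to $0$ at $+\infty$. If $\lim_{t\to\infty}s_t(c)=0$ almost everywhere, then $d$ is finite.
\end{lemma}

\begin{proof}
By~\eqref{eq:horn} and~\eqref{eq:kingman}, for almost every $x$ the convex functions
\[
 \lambda\longmapsto\frac1{g_n}L_m^+(e^{-\lambda g_n}c_n)=\int_\lambda^\infty\min(m,d_n(\theta))\dd\theta
\]
converge to $F_m$ at rational points. All these functions are $m$-Lipschitz, so they converge everywhere. By convexity, $\min(m,d_n(\lambda))\to-F_m'(\lambda)$ wherever $F_m$ is differentiable. Thus, outside a countable set, $d_n(\lambda)$ has a limit which does not depend on $x$. Let $d$ be its right-continuous version. By dominated convergence $F_m\le F_m^1$ tends to $0$ at $+\infty$, and~\eqref{eq:F} follows.

If $s_t(c)\to0$, dominated convergence gives $\min(m,d(\lambda))\le F_m^1(\lambda-1)=o(m)$ as $m\to\infty$. Hence $d(\lambda)<\infty$.
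\end{proof}

The next lemma follows from a classical argument of Chacon and Ornstein~\cite{CO}.

\begin{lemma}
\label{lem:temp}
Almost everywhere, $g_{n+1}/g_n\to1$, and for all $i\ge0$ and $\eps>0$,
\[
 \sum_{n\ge1}\min\Big(1,\tau\big(\one{|c_i\circ T^n|>e^{\eps g_n}}\big)\Big)<\infty.
\]
\end{lemma}

\begin{proof}
Let $f\ge0$ be integrable, and put $h_n:=f\circ T^n-\eps g_n$. Since $h_n=h_{n-1}\circ T-\eps g$, we have $\int h_n^+\le\int h_{n-1}^+-\eps\int_{\{h_n>0\}}g$. Therefore
\[
 \sum_{n\ge1}\int_{\{f\circ T^n>\eps g_n\}}g\dd\mu\le\frac1\eps\int f\dd\mu.
\]
For the first claim take $f=g$. For the second take $f=\log^+s_t(c_i)$, and integrate over $t\in(0,1)$.
\end{proof}

We come to the main lemma. For $M=\mathbb C$, the first recursion in its proof is the one behind Garsia's proof of Hopf's maximal lemma~\cite{Garsia}. The essential point here is that the lower bound in~\eqref{eq:main} is the full growth rate of the cocycle, and not merely $0$.

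\begin{lemma}
\label{lem:main}
Let $b$ be an integrable cocycle over a measure preserving transformation $S$ of $(X,\mu)$, not necessarily ergodic, and let $m\ge1$. There are measurable fields of projections $p_j,q_j$, $j\ge1$, such that
\begin{equation}
\label{eq:pq}
 \|b_n(1-p_j)\|\le1\quad\text{and}\quad q_j\le b_n^*b_n\qquad(0\le n\le j).
\end{equation}
Moreover, both for $t_j:=\min(m,\tau(p_j))$ and for $t_j:=\min(m,\tau(q_j))$, and for all $N\ge1$,
\begin{equation}
\label{eq:main}
 \sum_{j=1}^N\int L_{t_j(x)}(b(x))\dd\mu(x)\ \ge\ \int L_m^+(b_N)\dd\mu.
\end{equation}
\end{lemma}

\begin{proof}
Define by functional calculus
\[
 A_0:=1,\qquad y_j:=b^*(A_{j-1}\circ S)b,\qquad A_j:=\max(y_j,1),\qquad p_j:=\one{y_j>1}.
\]
Since $A_j\ge1$ and $A_j\ge y_j$, induction gives $A_j\ge b_n^*b_n$ for $0\le n\le j$. As $A_j(1-p_j)=1-p_j$, this proves the first half of~\eqref{eq:pq}. By~\eqref{eq:horn},
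\[
 L_m^+(A_j)=L_m^+(y_j)=L_{t_j}(y_j)\le2L_{t_j}(b)+L_m^+(A_{j-1})\circ S.
\]
In particular each $L_m^+(A_j)$ is integrable. We integrate, sum over $j\le N$, and use $L_m^+(A_N)\ge2L_m^+(b_N)$ to obtain~\eqref{eq:main}.

\smallskip

Now exchange the maximum for a minimum:
\[
 B_0:=1,\qquad y_j:=b^*(B_{j-1}\circ S)b,\qquad B_j:=\min(y_j,1),\qquad q_j:=\one{y_j>1}.
\]
Induction gives $q_j\le B_j\le b_n^*b_n$ for $0\le n\le j$. By polar decomposition, there are partial isometries $u_j$ such that
\[
 (B_{j-1}^{1/2}\circ S)\,b=u_jy_j^{1/2}=w_jB_j^{1/2},\qquad\text{where } w_j:=u_j\max(y_j,1)^{1/2}.
\]
Iterating this identity yields $b_N=(w_1\circ S^{N-1})(w_2\circ S^{N-2})\cdots w_NB_N^{1/2}$. Since $B_N\le1$, we get from~\eqref{eq:horn} that $\int L_m^+(b_N)\le\sum_{j\le N}\int L_m^+(w_j)$. Finally $y_j\le b^*b$, so
\[
 L_m^+(w_j)\le\tfrac12L_m^+(y_j)=\tfrac12L_{t_j}(y_j)\le L_{t_j}(b).\qedhere
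\]
\end{proof}

\section{Proof of the multiplicative ergodic theorem}
\label{sec:proof}

We only consider points whose forward orbit avoids the null sets met along the way, and we often omit $x$ from the notation.

\begin{definition}
Let $\lambda\in\R$. A projection $p$ is \emph{$\lambda$-slow} at $x$ if $\limsup_ng_n^{-1}\log\|c_np\|<\lambda$. A projection $q$ is \emph{$\lambda$-fast} at $x$ if $q=y_nc_n$ for all large $n$, with $y_n\in M$ and $\limsup_ng_n^{-1}\log\|y_n\|<-\lambda$.
\end{definition}

If $p$ is $\lambda$-slow and $q$ is $\lambda$-fast, then $qp=y_nc_np\to0$, so $qp=0$. Also $d_n(\lambda)\le\tau(1-p)$ for large $n$. By Lemma~\ref{lem:dim} and right-continuity,
\begin{equation}
\label{eq:slow}
 \tau(1-p)\ge d(\lambda)\qquad\text{for every $\lambda$-slow $p$}.
\end{equation}
Slow projections can be pulled back. If $p$ is $\lambda$-slow at $T^ix$, then for every $K$,
\begin{equation}
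\label{eq:pull}
 p':=\Ker\big((1-p)c_i(x)\big)\wedge\one{|c_i(x)|\le K}\quad\text{is $\lambda$-slow at $x$},
\end{equation}
because $c_{n+i}(x)p'=c_n(T^ix)\,p\,c_i(x)p'$.

We first check that it is enough to control the multiples of a fixed time $k\ge1$.

\begin{lemma}
\label{lem:fill}
Let $\theta\in\R$, $\delta>0$ and $C<\infty$.
\begin{enumerate}[\rm(a)]
\item If $\|c_{kn}p\|\le Ce^{\theta g_{kn}}$ for all $n$, and $\lambda>\theta$, then there is a $\lambda$-slow $p'\le p$ with $\tau(p-p')<\delta$.
\item If $q=y_nc_{kn}$ and $\|y_n\|\le Ce^{-\theta g_{kn}}$ for all $n$, and $\lambda<\theta$, then there is a $\lambda$-fast $q'\le q$ with $\tau(q-q')<\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $0<\eps<|\lambda-\theta|$. For (a), write $N=kn+i$ with $0\le i<k$, and put $\pi_N:=\one{|c_i\circ T^{kn}|>e^{\eps g_{kn}}}$. By Lemma~\ref{lem:temp}, $\sum_{N\ge N_0}\tau(\pi_N)<\delta$ for some $N_0$. Let $p':=p\wedge\bigwedge_{N\ge N_0}\Ker(\pi_Nc_{kn})$. For $N\ge N_0$,
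\[
 \|c_Np'\|=\|(c_i\circ T^{kn})(1-\pi_N)c_{kn}p'\|\le Ce^{(\theta+\eps)g_{kn}}.
\]
Since $g_N/g_{kn}\to1$, the projection $p'$ is $\lambda$-slow.

For (b), write $N=kn-i$ with $0\le i<k$, put $\pi_N:=\one{|c_i^*\circ T^N|>e^{\eps g_N}}$, and choose $N_0$ in the same way. Let $q':=q\wedge\bigwedge_{N\ge N_0}\Ker(\pi_Ny_n^*)$. For $N\ge N_0$,
\[
 q'=q'q=\big[q'y_n(1-\pi_N)(c_i\circ T^N)\big]c_N,
\]
and the bracket has norm at most $Ce^{-\theta g_{kn}+\eps g_N}$.
\end{proof}

\begin{proposition}
\label{prop:exist}
For almost every $x$, every regular $\lambda$ and every $\delta>0$, there are a $\lambda$-slow $p$ and a $\lambda$-fast $q$ such that $\tau(1-p)<d(\lambda)+\delta$ and $\tau(q)>d(\lambda)-\delta$.
\end{proposition}

\begin{proof}
Slow projections remain slow when $\lambda$ increases, and fast ones remain fast when $\lambda$ decreases. By continuity of $d$ at regular points, countably many pairs $(\lambda,\delta)$ suffice. We may therefore fix $\lambda$ and $\delta$, and allow ourselves to lose a constant multiple of $\delta$.

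\smallskip

\emph{Step 1: dimensions.} Let $\theta$ be regular, and fix an integer $m>d(\theta)+\delta$. Apply Lemma~\ref{lem:main} to $b:=e^{-\theta g_k}c_k$ over $S:=T^k$. For $h\in\R$ and $0\le t\le m$,
\[
 L_t(b)\le L_m^+(e^{-(\theta+h)g_k}c_k)+htg_k.
\]
Let $\nu_k$ be the probability measure $k^{-1}g_k\mu$. The right-hand side of~\eqref{eq:main} is at least $NkF_m(\theta)$. Hence, for both choices of $t_j$,
\[
 F_m(\theta)\le F_m^k(\theta+h)+h\int\frac1N\sum_{j=1}^Nt_j\dd\nu_k.
\]
By~\eqref{eq:F}, $F_m'(\theta)=-d(\theta)$. We use the last inequality with a small $h$ of each sign, and then choose $k$ large. For this $k$ and all $N$,
\[
 \Big|\int\frac1N\sum_{j=1}^Nt_j\dd\nu_k-d(\theta)\Big|\le\frac\delta2.
\]
As $0\le t_j\le m$, Fatou's lemma shows that each of the inequalities
\begin{equation}
\label{eq:events}
 \liminf_j\tau(p_j)<d(\theta)+\delta,\qquad\limsup_j\tau(q_j)>d(\theta)-\delta
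\end{equation}
holds on a set of positive measure.

\smallskip

\emph{Step 2: slow projections.} Choose a regular $\theta<\lambda$ with $d(\theta)<d(\lambda)+\delta$, and a point where the first inequality of~\eqref{eq:events} holds. As in~\cite{Lance,Yeadon}, we take a weak limit. Let $z$ be a weak limit of $1-p_j$, along a subsequence which realizes the lower limit. Then $0\le z\le1$, and $\tau(1-z)<d(\theta)+\delta$ by lower semicontinuity. The graph of $b_n$ is weakly closed, so~\eqref{eq:pq} gives $\|b_nz\|\le1$ for all $n$.

Put $p:=\one{z>\eta}$. Then $\|b_np\|\le1/\eta$ and $1-p\le(1-z)/(1-\eta)$, so $\tau(1-p)<d(\theta)+\delta$ for small $\eta>0$. By Lemma~\ref{lem:fill}, every point of some set of positive measure has a $\lambda$-slow projection whose complement has trace less than $d(\lambda)+3\delta$. Since $T$ is conservative and ergodic, almost every orbit visits this set. Now~\eqref{eq:pull}, with $K$ large, gives the same conclusion almost everywhere, with $4\delta$. This proves the assertion about slow projections.

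\smallskip

\emph{Step 3: fast projections.} Choose a regular $\theta>\lambda$ with $d(\theta)>d(\lambda)-\delta$, and a point where the second inequality of~\eqref{eq:events} holds. Let $z$ be a weak limit of $q_j$, along a subsequence on which $\tau(q_j)>d(\theta)-\delta$. By~\eqref{eq:pq}, $z\le b_n^*b_n$ for all $n$.

We must check that no trace is lost in the limit. By Step 2 there is a $\theta$-slow $p$ with $\tau(1-p)<\infty$. We have $\|q_jp\|\le\|b_jp\|\to0$. For large $j$ this forces $q_j\wedge p=0$, so $\tau(q_j)\le\tau(1-p)$. Hence $\tau(q_jpq_j)\le\|q_jp\|^2\tau(q_j)\to0$. Along our subsequence,
\[
 \tau(z)\ge\tau(z(1-p))=\lim\tau(q_j(1-p))\ge d(\theta)-\delta>d(\lambda)-2\delta.
\]
For small $\eta>0$, the projection $\one{z>\eta}\le\eta^{-1}b_n^*b_n$ has trace greater than $d(\lambda)-2\delta$. By Lemma~\ref{lem:fill}, every point of some set of positive measure has a $\lambda$-fast $q$ with $\tau(q)>d(\lambda)-3\delta$.

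For almost every $x$, some $T^ix$ lies in this set. Take such a $q$ at $T^ix$, and a $\lambda$-slow $p$ at $T^ix$ with $\tau(1-p)<d(\lambda)+\delta$. Then $1-p-q$ is a projection of trace less than $4\delta$. Put $a:=c_i(x)$. Letting $K\to\infty$ in~\eqref{eq:pull} and using~\eqref{eq:slow}, we find $\rk((1-p)a)\ge d(\lambda)$. Therefore $\rk(qa)>d(\lambda)-4\delta$. For small $\eta>0$, the projection $q':=\one{|qa|>\eta}$ has trace greater than $d(\lambda)-4\delta$, and $q'=vqa$ for some $v\in M$. From $q=y_nc_n(T^ix)$ we get $q'=vy_nc_{n+i}(x)$, so $q'$ is $\lambda$-fast at $x$.
\end{proof}

From now on, $V_\lambda$ denotes the supremum of all $\lambda$-slow projections at $x$. We shall see that this agrees with the notation of Theorem~\ref{thm:main}. The next lemma concerns a single point $x$.

\begin{lemma}
\label{lem:limit}
Let $\rho\in[-\infty,+\infty)$, and let $D$ be a countable dense subset of $(\rho,+\infty)$. Assume that for every $\delta>0$:
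\begin{enumerate}[\rm(a)]
\item for each $\lambda\in D$ there are a $\lambda$-slow $p$ and a $\lambda$-fast $q$ with $\tau(1-p-q)<\delta$;
\item for some $\lambda\in D$ there is a $\lambda$-slow $p$ with $\tau(1-p)<\delta$.
\end{enumerate}
Define $\Lambda\ge e^\rho$ by $\one{\Lambda\le r}=\bigwedge_{e^\lambda>r}V_\lambda$ for $r\ge e^\rho$. Then $\Lambda\in\tM$, and conclusions {\rm(i)} and {\rm(ii)} of Theorem~\ref{thm:main} hold at $x$, with $\rho$ in place of $\kappa$.
\end{lemma}

\begin{proof}
By (b), $\tau(1-V_\lambda)\to0$ as $\lambda\to+\infty$, so the formula defines an element of $\tM$. For $\lambda>\rho$,
\begin{equation}
\label{eq:sandwich}
 \one{\Lambda<e^\lambda}\le V_\lambda\le\one{\Lambda\le e^\lambda}.
\end{equation}
Choose $p_\lambda,q_\lambda$ as in (a), with $\sum_{\lambda\in D}\tau(1-p_\lambda-q_\lambda)<\delta/3$. Choose $\lambda_*\in D$ and a $\lambda_*$-slow $p_*$ with $\tau(1-p_*)<\delta/3$. Choose $K_n$ with $\sum_n\tau(\one{|c_n|>K_n})<\delta/3$. Set
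\[
 P:=p_*\wedge\bigwedge_{\lambda\in D}(p_\lambda+q_\lambda)\wedge\bigwedge_n\one{|c_n|\le K_n}.
\]
Then $\tau(1-P)<\delta$, and each $c_nP$ is bounded.

Put $\Lambda_n:=\max(|c_n|^{1/g_n},e^\rho)$, and $E_n(\lambda):=\one{\Lambda_n\le e^\lambda}$ for $\lambda\in D$. Writing $q_\lambda=y_nc_n$, we have
\[
 \|(1-E_n(\lambda))p_\lambda\|\le e^{-\lambda g_n}\|c_np_\lambda\|\to0,\qquad
 \|E_n(\lambda)q_\lambda\|=\|y_nc_nE_n(\lambda)\|\le e^{\lambda g_n}\|y_n\|\to0.
\]
Since $V_\lambda p_\lambda=p_\lambda$ and $V_\lambda q_\lambda=0$, it follows that
\begin{equation}
\label{eq:proj}
 \|(E_n(\lambda)-V_\lambda)P\|\to0\qquad(\lambda\in D).
\end{equation}
Let $R:=e^{\lambda_*}$. Take $\lambda_1<\dots<\lambda_l=\lambda_*$ in $D$, such that the points $e^{\lambda_i}$ divide $[e^\rho,R]$ into intervals of length at most $\eta$. Then $\min(\Lambda_n,R)$ is within $\eta$ in norm of $R-\sum_{i<l}(e^{\lambda_{i+1}}-e^{\lambda_i})E_n(\lambda_i)$. By~\eqref{eq:sandwich}, the same holds for $\Lambda$ and the $V_{\lambda_i}$. So~\eqref{eq:proj} gives $\|(\min(\Lambda_n,R)-\min(\Lambda,R))P\|\to0$. Moreover $(\Lambda-R)^+P=0$. When $g_n\ge1$ we have $(r-R)^+\le R(r/R)^{g_n}$ for $r\ge0$, so
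\[
 \|(\Lambda_n-R)^+P\|\le Re^{-\lambda_*g_n}\|c_np_*\|\to0.
\]
This proves (i).

Let $0\ne\xi\in PH$. The number $e^\chi:=\lim\|\Lambda^n\xi\|^{1/n}$ is the maximum of the support of the spectral measure of $\xi$. For $\lambda\in D$ we have $\xi=p_\lambda\xi+q_\lambda\xi$ and $V_\lambda\xi=p_\lambda\xi$. If $\lambda>\chi$, then $\xi=p_\lambda\xi$ by~\eqref{eq:sandwich}, so $\|c_n\xi\|\le e^{\lambda g_n}$ for large $n$. If $\lambda<\chi$, then $q_\lambda\xi\ne0$, and $\|q_\lambda\xi\|\le\|y_n\|\|c_n\xi\|$ gives $\|c_n\xi\|\ge e^{\lambda g_n}$ for large $n$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:dim} provides $d$ and the last assertion. By Proposition~\ref{prop:exist}, Lemma~\ref{lem:limit} applies with $\rho=\kappa$ and any countable dense set of regular points. This gives (i) and (ii).

Let $\lambda$ be regular. We have $q\le1-V_\lambda\le1-p$ for all $\lambda$-fast $q$ and $\lambda$-slow $p$, so $\tau(1-V_\lambda)=d(\lambda)$. Since $d$ is finite and continuous at $\lambda$, it follows that $V_\lambda=\bigwedge_{\lambda'>\lambda}V_{\lambda'}=\one{\Lambda\le e^\lambda}$. We may include $\lambda$ in $D$. Then~\eqref{eq:proj} shows that $V_\lambda$ is the strong limit of $E_n(\lambda)$, so it is measurable.

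Let $Z:=\Ker((1-V_\lambda(Tx))c(x))$. If $p$ is $\lambda$-slow at $Tx$, then
\[
 \Ker((1-p)c(x))=Z\wedge\Ker((V_\lambda(Tx)-p)c(x)),
\]
and $\tau(V_\lambda(Tx)-p)$ can be made arbitrarily small. By~\eqref{eq:pull}, there are $\lambda$-slow $p'\le Z$ with $\tau(Z-p')$ arbitrarily small. Hence $Z\le V_\lambda(x)$. As $\tau(1-Z)\le d(\lambda)=\tau(1-V_\lambda(x))<\infty$, equality holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BHL}]
Take $g=1$. By the Cauchy--Schwarz inequality, $L_m^+(c)\le\sqrt m\,\|\log|c|\|_{L^2(M,\tau)}$. So $c$ is integrable, and for $\lambda>0$, \eqref{eq:F} gives $\lambda\min(m,d(\lambda))\le F_m(0)=O(\sqrt m)$. Thus $\kappa\le0$. The same holds for $\check c:=(c^*)^{-1}$, since $|\check c|=|c|^{-1}$.

We have $\check c_n=(c_n^*)^{-1}$, and $p=y_n\check c_n$ is equivalent to $c_np=y_n^*$. Hence the $\lambda$-slow projections of $c$ are the $(-\lambda)$-fast projections of $\check c$, and likewise with $c$ and $\check c$ exchanged. Apply Proposition~\ref{prop:exist} to $c$ for $\lambda>0$, and to $\check c$ at $-\lambda$ for $\lambda<0$. The hypotheses of Lemma~\ref{lem:limit} then hold with $\rho=-\infty$. Let $P_i$ be the resulting projection for $\delta=2^{-i}$, and take $H_x:=\bigcup_l(\bigwedge_{i\ge l}P_i)H$.
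\end{proof}

Limits in measure are unique, so $\Lambda$ is the limit operator of~\cite{BHL}. When $X$ is a single point we obtain the following.

\begin{corollary}[Powers of one operator]
\label{cor:HS}
Let $a\in M$. Then $\max(|a^n|^{1/n},e^\kappa)$ converges almost uniformly to an operator $\Lambda$. For $r\ge e^\kappa$, the range of $\one{\Lambda\le r}$ is the closure of
\[
 \{\xi\in H:\ \limsup_n\|a^n\xi\|^{1/n}\le r\}.
\]
In particular, it is invariant under every bounded operator commuting with $a$.
\end{corollary}

\begin{proof}
By (ii), this set contains the ranges of the projections $P\wedge\one{\Lambda\le r}$, whose supremum is $\one{\Lambda\le r}$. Conversely, let $\lambda$ be regular with $e^\lambda>r$. A vector of the set is annihilated by all $\lambda$-fast projections, and their supremum is $1-V_\lambda$.
\end{proof}

In a $\mathrm{II}_1$ factor, these are the Haagerup--Schultz subspaces of the closed discs centred at $0$~\cite[Theorem 8.1]{HS}. They are described in~\cite{HS} by the growth of $\|a^n\xi_n\|$ along sequences $\xi_n\to\xi$. The corollary shows that constant sequences already give a dense subspace.

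\begin{remark}
Neither $P$ nor $\kappa$ can be removed from Theorem~\ref{thm:main}. The direct sum $a$ of the nilpotent Jordan blocks of sizes $k=1,2,\dots$ lies in an algebra with a finite trace, and has $\Lambda=0$. If $\xi$ has coordinate $1/k$ on the cyclic basis vector of the $k$-th block, then $\|a^n\xi\|^{1/n}\to1$. For a weighted shift in $B(H)$ whose weights form rapidly growing blocks of $1$'s and $2$'s, $|a^n|^{1/n}$ does not converge, even weakly.
\end{remark}

\section{Oseledets splitting, invertible base}
\label{sec:split}

We first show that the quotient by $V_\lambda$ has no exponent below $\lambda$. The proof uses the classical device of rescaling the corner of a triangular cocycle.

\begin{lemma}
\label{lem:quot}
Let $\lambda$ be regular, $V:=V_\lambda$ and $W:=1-V$. The cocycle $\bar c:=(W\circ T)c$ has products $\bar c_n=(W\circ T^n)c_n$, and its dimension function equals $d(\lambda)$ on $(-\infty,\lambda)$.
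\end{lemma}

\begin{proof}
Replacing $c$ by $e^{-\lambda g}c$, we may assume that $\lambda=0$. By Theorem~\ref{thm:main}(iii), $\bar cV=0$, which gives the formula for $\bar c_n$. Since $\rk\bar c_n\le d(0)$, the dimension function $\bar d$ of $\bar c$ is finite. Let $\theta<0$ be regular for $\bar c$, and let $Y$ be the supremum of the $\theta$-slow projections of $\bar c$. Then $Y\ge V$ and $\tau(1-Y)=\bar d(\theta)$. It suffices to prove that $Y=V$.

We have $(1-Y\circ T)cY=(1-Y\circ T)\bar cY=0$. So the cocycle $a:=cY$ has products
\[
 a_n=c_nY=c_nV+\bar c_nY+O_n,\qquad O_n:=(V\circ T^n)c_n(Y-V).
\]
If $p$ is $0$-slow for $c$, then $p+W$ is $0$-slow for the cocycle $cV$. By Proposition~\ref{prop:exist} and~\eqref{eq:slow}, the dimension function of $cV$ vanishes on $[0,+\infty)$. The same holds for $\bar cY$. By~\eqref{eq:F},
\begin{equation}
\label{eq:diag}
 \int L_1^+(c_kV)\dd\mu+\int L_1^+(\bar c_kY)\dd\mu=o(k).
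\end{equation}

For $0<\eta\le1$ put $G:=\eta V+W$. The cocycle $a^\eta:=(G\circ T)aG^{-1}$ has products
\[
 a_k^\eta=c_kV+\bar c_kY+\eta O_k=\tfrac{1+\eta}2\,a_k+\tfrac{1-\eta}2\,(J\circ T^k)a_kJ,\qquad J:=W-V.
\]
As $J$ is unitary, $s_t(a_k^\eta)\le s_{t/2}(a_k)$, so $a^\eta$ is integrable. It has the same dimension function as $a$, because $G$ and $G^{-1}$ are uniformly bounded. The operators $c_kV$ and $\bar c_kY$ have orthogonal ranges and orthogonal supports. Hence
\[
 s_t(a_k^\eta)\le\max\big(s_{t/3}(c_kV),s_{t/3}(\bar c_kY)\big)+\eta\,s_{t/3}(O_k).
\]
Let $d_a$ be the dimension function of $a$. By~\eqref{eq:F} and Fatou's lemma, with dominating function $\log^+s_{t/2}(a_k)$,
\[
 \int_0^\infty\min(1,d_a)\le\limsup_{\eta\to0}\frac1k\int L_1^+(a_k^\eta)\dd\mu
 \le\frac3k\int\big(L_1^+(c_kV)+L_1^+(\bar c_kY)\big)\dd\mu.
\]
By~\eqref{eq:diag}, $d_a=0$ on $(0,+\infty)$. For $\lambda'>0$, Proposition~\ref{prop:exist} now gives $\lambda'$-slow projections $p$ of $a$ with $\tau(1-p)$ arbitrarily small. Each $p\wedge Y$ is $\lambda'$-slow for $c$. Therefore $Y\le\bigwedge_{\lambda'>0}V_{\lambda'}=V$.
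\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Consider the cocycle $c':=c^*\circ T^{-1}$ over $T^{-1}$, with $g':=g\circ T^{-1}$. We have $c'_n=c_n^*\circ T^{-n}$ and $g'_n=g_n\circ T^{-n}$. So $c'$ has the same functions $F_m$ as $c$, and hence the same dimension function. Let $V'_\lambda$ be its filtration, and put $U_\lambda:=1-V'_\lambda$. Then $\tau(U_\lambda)=d(\lambda)$. Theorem~\ref{thm:main}(iii) gives $V'_\lambda(Tx)=\Ker(U_\lambda(x)c(x)^*)$, which says that $U_\lambda(Tx)$ is the range projection of $c(x)U_\lambda(x)$.

Apply Lemma~\ref{lem:quot} to $c'$. The products of its quotient are $(c_nU_\lambda)^*\circ T^{-n}$. So the cocycle $cU_\lambda$, whose products are $c_nU_\lambda$, has dimension function $d(\lambda)$ on $(-\infty,\lambda)$.

Suppose that $Z:=U_\lambda\wedge V_\lambda$ is non-zero at $x$. Choose a $\lambda$-slow $p$ with $\tau(V_\lambda-p)<\tau(Z)$. Then $Z\wedge p\ne0$, and $p$ is $\theta$-slow for some $\theta<\lambda$. The projection $1-U_\lambda+Z\wedge p$ is $\theta$-slow for $cU_\lambda$, and its complement has trace less than $d(\lambda)$. By~\eqref{eq:slow}, this happens only on a null set. Thus $U_\lambda\wedge V_\lambda=0$ almost everywhere.

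Kaplansky's formula $p\vee q-q\sim p-p\wedge q$ now gives $\tau(U_\lambda\vee V_\lambda-V_\lambda)=d(\lambda)=\tau(1-V_\lambda)$, so $U_\lambda\vee V_\lambda=1$. For regular $\lambda'>\lambda$, it gives $\tau(U_\lambda-U_\lambda\wedge V_{\lambda'})=\tau(1-V_{\lambda'})=d(\lambda')$.
\end{proof}

Every matrix is similar to one which is arbitrarily close to a diagonal matrix. Combining our estimates with Pesin's Lyapunov norms~\cite{Pesin} gives the same statement for finite traces, with the error measured in operator norm.

\begin{corollary}
\label{cor:normal}
Let $\tau$ be finite, $a\in M$ and $\eps>0$. There are an invertible $w\in\tM$ and a normal $b\in M$ such that $\|w^{-1}aw-b\|\le\eps$.
\end{corollary}

\begin{proof}
Let $X$ be a point. Choose regular $\lambda_0<\dots<\lambda_l$ with $e^{\lambda_0}<\eps$, $e^{\lambda_i}-e^{\lambda_{i-1}}<\eps$ and $e^{\lambda_l}>\|a\|$, so that $V_{\lambda_l}=1$. The projections $E_0:=V_{\lambda_0}$ and $E_i:=U_{\lambda_{i-1}}\wedge V_{\lambda_i}$ are $a$-invariant. By Theorem~\ref{thm:split}, $E_i\wedge V_{\lambda_{i-1}}=0$, and comparing traces gives $E_i\vee V_{\lambda_{i-1}}=V_{\lambda_i}$. So there are partial isometries $v_i$ from $V_{\lambda_i}-V_{\lambda_{i-1}}$ onto $E_i$. Put $v_0:=E_0$. The operator $v:=\sum_iv_i$ has dense range, so it is invertible in $\tM$, and $v^{-1}av=\bigoplus_iv_i^*av_i$. We may therefore treat each block separately, replacing $M$ by $E_iME_i$ and $a$ by $aE_i$.

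Let $i\ge1$, and choose $0<r<e^{\lambda_{i-1}}$ and $R>e^{\lambda_i}$ with $R-r\le\eps$. The block has no non-zero $\lambda_{i-1}$-slow projection. So $a$ is injective, hence invertible in $\tM$, and its dimension function equals $\tau(1)$ below $\lambda_{i-1}$. By~\eqref{eq:slow} this function vanishes above $\lambda_i$. The adjoint $a^*$ has the same dimension function. By Proposition~\ref{prop:exist}, there are projections $p$, with $\tau(1-p)$ arbitrarily small, which are $(\log R)$-slow for $a$ and $(\log r)$-fast for $a^*$. For these, $R^{-n}\|a^np\|$ and $r^n\|a^{-n}p\|$ decay exponentially. Hence the series
\[
 Q:=\sum_{n\ge0}R^{-2n}|a^n|^2+\sum_{n\ge1}r^{2n}|a^{-n}|^2
\]
converges in measure. We have $Q\ge1$, and comparing coefficients gives $r^2Q\le a^*Qa\le R^2Q$. So the modulus of $Q^{1/2}aQ^{-1/2}$ lies between $r$ and $R$. The isometry $u$ in its polar decomposition is unitary because $\tau$ is finite, and $\|Q^{1/2}aQ^{-1/2}-ru\|\le\eps$.

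For $i=0$, keep only the first series, with $R=\eps$. Then $\|Q^{1/2}aQ^{-1/2}\|\le\eps$.
\end{proof}

\end{document}
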